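\documentclass[a4paper,USenglish,cleveref,autoref,thm-restate]{lipics-v2021}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\rise}{\mathrm{rise}}
\newcommand{\exc}{\mathrm{ex}}
\hideLIPIcs
\nolinenumbers

\title{Light Euclidean Steiner Spanners: A Short Proof}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Light Euclidean Steiner Spanners: A Short Proof}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Computational geometry}
\keywords{Geometric spanner, Steiner point, lightness, shallow-light tree}

\begin{document}

\maketitle

\begin{abstract}
The lightness of a Euclidean spanner compares its weight with that of a minimum spanning tree. Bhore and T\'oth (2022) proved that every finite planar point set has a Steiner $(1+\eps)$-spanner of lightness $O(\eps^{-1})$, and that lightness $\Omega(\eps^{-d/2})$ is sometimes necessary in $\R^d$. Their upper bound rests on a subdivision into special histograms and several recursive constructions inside the faces.

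We give a short proof of the upper bound. For each of $O(\eps^{-1/2})$ directions, we rescale the plane, take a light $5$-spanner, and replace each of its edges by a constant number of shallow-light trees. The trees supply a constant fraction of a short path between any two points, and induction on the distance supplies the rest. The only outside result we need is that Delaunay triangulations have constant stretch. With the greedy spanner as a starting point and one more counting argument, the construction also attains the optimal lightness $O(\eps^{-d/2})$ in every fixed dimension $d$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{geometric graph} has points of $\R^d$ as vertices, and its edges are weighted by their Euclidean lengths. It is a \emph{Steiner $t$-spanner} for a finite set $S\subset\R^d$ if any two points $a,b\in S$ are joined in it by a path of weight at most $t\,\|ab\|$. We call $t$ the \emph{stretch}, and the vertices outside $S$ \emph{Steiner points}. When there are none, we simply speak of a \emph{$t$-spanner}. The \emph{lightness} of the graph is its total weight divided by the weight of a minimum spanning tree $\MST(S)$. The book by Narasimhan and Smid~\cite{NS07} covers the classical theory.

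\subparagraph{Lightness.}
In the plane, Keil and Gutwin~\cite{KG92} proved that the Delaunay triangulation has stretch at most $2.42$. Levcopoulos and Lingas~\cite{LL92} and Alth\"ofer et al.~\cite{ADDJS93} pruned it to constant lightness, losing only a constant factor in the stretch. For any fixed $d$ and $t>1$, the greedy $t$-spanner in $\R^d$ has constant lightness~\cite{DNS95,NS07}. For $t=1+\eps$, Le and Solomon~\cite{LS19} determined that the best lightness without Steiner points is $\eps^{-d}$ in the worst case, up to a factor of $O(\log\eps^{-1})$.

\subparagraph{Euclidean Steiner spanners.}
Solomon~\cite{Sol15} used Steiner points to reduce the weight of planar \emph{shallow-light trees}, which approximate the distances from a single source. Building on these trees, Le and Solomon~\cite{LS20} obtained Steiner $(1+\eps)$-spanners of lightness $O(\eps^{-1}\log\Delta)$ in the plane, where $\Delta$ is the spread of $S$. Bhore and T\'oth~\cite{BT21,BT22} removed the logarithm, and proved a lower bound of $\Omega(\eps^{-d/2})$ for all $d\geq 2$. We know of no other proof of their planar upper bound. For $d\geq3$, Le and Solomon~\cite{LS23} achieved $\tilde O(\eps^{-(d+1)/2})$, and the remaining gap is listed as open in~\cite{BKMTWW26,FKT26}. Table~\ref{tab:bounds} collects these bounds.

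\begin{table}[htbp]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Dimension & Lower bound & Previous upper bound & This paper\\
\hline
$d=2$ & $\Omega(\eps^{-1})$~\cite{BT22} & $O(\eps^{-1})$~\cite{BT22} & $O(\eps^{-1})$, new proof\\
$d\geq3$ & $\Omega(\eps^{-d/2})$~\cite{BT22} & $\tilde O(\eps^{-(d+1)/2})$~\cite{LS23} & $O(\eps^{-d/2})$\\
\hline
\end{tabular}
\caption{\label{tab:bounds}Lightness of Steiner $(1+\eps)$-spanners in $\R^d$. Constants may depend on $d$, and $\tilde O$ suppresses powers of $\log\eps^{-1}$.}
\end{table}

\subparagraph{Our Contribution.}
In Sections~\ref{sec:pre}--\ref{sec:dir} we give a new proof of the main theorem of Bhore and T\'oth~\cite[Theorem~2]{BT22}.

\begin{restatable}{theorem}{planetheorem}\label{thm:plane}
Let $S\subset\R^2$ be finite and let $\eps\in(0,1]$. Then $S$ has a Steiner $(1+\eps)$-spanner of lightness $O(\eps^{-1})$.
\end{restatable}

The original proof~\cite[Sections~4--9]{BT22} refines a window partition into tame and thin histograms. It then develops shallow-light trees for several kinds of rectilinear paths, and builds a spanner for each kind of face by a recursion on shadows. Our proof needs no subdivision, and rests on three observations.
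\begin{enumerate}
\item It suffices to build a constant fraction of each spanner path, provided that the missing parts are segments between points of $S$ (Section~\ref{sec:redux}).
\item Once such gaps are allowed, a single shallow-light tree construction handles an arbitrary point set, because a greedy scan thins the set to a nearly horizontal one (Section~\ref{sec:slt}).
\item A light spanner of \emph{constant} stretch, taken in rescaled coordinates, tells us where to put the trees (Section~\ref{sec:dir}).
\end{enumerate}
The argument extends to higher dimensions, where it matches the lower bound of~\cite{BT22}. We prove the extension in Section~\ref{sec:high}, which is not needed for Theorem~\ref{thm:plane}.

\begin{restatable}{theorem}{spacetheorem}\label{thm:space}
Let $d\geq2$ be a constant, let $S\subset\R^d$ be finite, and let $\eps\in(0,1]$. Then $S$ has a Steiner $(1+\eps)$-spanner of lightness $O(\eps^{-d/2})$.
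\end{restatable}

\subparagraph{Relation to earlier techniques.}
From~\cite{BT22} we keep the plan of spending lightness $O(\eps^{-1/2})$ on each of $O(\eps^{-1/2})$ directions, and the use of two shallow-light trees with a common source. Our tree is a variant of Solomon's~\cite{Sol15}. Le and Solomon~\cite{LS20} already let such a tree rely on paths between closer pairs of input points, for points in a small disk. One linear map per direction is used by Bhore et al.~\cite{BKMTWW26} to construct sparse noncrossing spanners. The path decomposition in Section~\ref{sec:dir} is a discrete form of the rising sun argument with which David~\cite{Dav84} found large pieces of Lipschitz graphs in regular curves. The summation over scales in Section~\ref{sec:high} is in the spirit of Jones's traveling salesman theorem~\cite{Jon90} and of the potential method in~\cite{LS23}.

\section{Preliminaries}\label{sec:pre}

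We write $\|X\|$ for the Euclidean weight of a segment, path, or geometric graph $X$.

\subparagraph{Scaled Coordinates.}
Fix $\eps\in(0,1]$ and a unit vector $u$, which we regard as pointing vertically up. For a point $p$, let $y(p)$ be its vertical coordinate, and let $x(p)$ be its horizontal coordinate \emph{multiplied by $\eps^{-1/2}$}. For a directed segment $pq$, put $\Delta x=|x(q)-x(p)|$ and $\Delta y=y(q)-y(p)$. Its weight and its \emph{scaled length} are, respectively,
\[
\|pq\|=\sqrt{\eps\,\Delta x^2+\Delta y^2}
\qquad\text{and}\qquad
\|pq\|_*=\sqrt{\Delta x^2+\Delta y^2}.
\]
Thus $\|pq\|\leq\|pq\|_*\leq\eps^{-1/2}\|pq\|$. We extend $\|\cdot\|_*$ to paths and graphs by summation.

For a polygonal path $P$ from $p$ to $q$, define its \emph{rise} and \emph{excess} by $\rise(P)=y(q)-y(p)$ and $\exc(P)=\|P\|-\rise(P)$. Both are additive under concatenation. A segment with $\Delta y>0$ satisfies
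\begin{equation}\label{eq:excess}
\exc(pq)=\frac{\eps\,\Delta x^2}{\|pq\|+\Delta y}\leq\frac{\eps\,\Delta x^2}{2\,\Delta y}.
\end{equation}

\subparagraph{Spanners of Constant Stretch.}
The next lemma is classical~\cite{ADDJS93,LL92}. We include its short derivation from the stretch bound for Delaunay triangulations.

\begin{lemma}\label{lem:five}
Every finite set $S\subset\R^2$ has a planar $5$-spanner $H$, without Steiner points, such that $\|H\|\leq15\,\|\MST(S)\|$.
\end{lemma}
\begin{proof}
The Delaunay triangulation is a $2.42$-spanner~\cite{KG92}, so $S$ has a $\frac52$-spanner $D$ that is planar as an abstract graph. (If $S$ is degenerate, triangulate a small perturbation of it.) Scan the edges of $D$ by nondecreasing weight, and add $pq$ to $H$ unless $H$ already has a $pq$-path of weight at most $2\|pq\|$. Then $H$ is a $5$-spanner, so it has a spanning tree $T$ with $\|T\|\leq5\,\|\MST(S)\|$. The edge added last to a cycle of $H$ is a heaviest one, so the cycle weighs more than three times any of its edges.

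Fix a plane embedding of $H$. The edges outside $T$ form a spanning tree of the dual graph. Rooting this tree assigns to each such edge $e$ its own incident face $F_e$. Since $e$ is not a bridge, the boundary of $F_e$ contains a cycle through $e$, and so its boundary walk has weight $\per(F_e)\geq3\|e\|$. All boundary walks together weigh $2\|H\|$. Hence $3(\|H\|-\|T\|)\leq2\|H\|$, that is, $\|H\|\leq3\|T\|$.
\end{proof}

\section{Upper Bound in the Plane: Reduction to Routes with Jumps}\label{sec:redux}

In this section we state the main lemma and derive Theorem~\ref{thm:plane} from it.

\begin{definition}[Route]
Let $G$ be a geometric graph and let $a,b\in S$. An \emph{$ab$-route} over $G$ is a polygonal path from $a$ to $b$ in which every step is either an edge of $G$ or a \emph{jump}. A jump may be any segment between two points of $S$.
\end{definition}

\begin{restatable}{lemma}{dirlemma}\label{lem:dir}
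There is a constant $c\geq1$ with the following property. For every finite $S\subset\R^2$, every $\eps\in(0,1]$, and every unit vector $u$, there is a geometric graph $G_u$ of weight $O(\eps^{-1/2}\|\MST(S)\|)$ such that any distinct $a,b\in S$ with $\angle(\overrightarrow{ab},u)\leq\frac12\sqrt\eps$ have an $ab$-route over $G_u$ in which
\begin{enumerate}
\item all steps together weigh at most $(1+c\eps)\|ab\|$, and
\item the steps other than jumps weigh at least $\frac1{256}\|ab\|$ in total.
\end{enumerate}
\end{restatable}

We prove Lemma~\ref{lem:dir} in Section~\ref{sec:dir}.

\planetheorem*

\begin{proof}
Put $\delta=\eps/(512c)$. Choose $O(\delta^{-1/2})$ unit vectors so that every direction is within angle $\frac12\sqrt\delta$ of one of them. Apply Lemma~\ref{lem:dir} to each, with $\delta$ in place of $\eps$, and let $G$ be the union of the resulting graphs. Then $\|G\|=O(\eps^{-1}\|\MST(S)\|)$.

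We show by induction on $\|ab\|$, which takes finitely many values, that $G$ joins any distinct $a,b\in S$ by a path of weight at most $(1+\eps)\|ab\|$. The lemma provides an $ab$-route of weight at most $(1+\frac\eps{512})\|ab\|$ whose jumps have total weight at most
\[
\left(1+\frac\eps{512}-\frac1{256}\right)\|ab\|\leq\frac{511}{512}\,\|ab\|.
\]
In particular, every jump is shorter than $ab$. By induction, we may replace each jump by a path in $G$ that is at most $1+\eps$ times as heavy. The result is a walk from $a$ to $b$ in $G$ of weight at most
\[
\left(1+\frac\eps{512}\right)\|ab\|+\eps\cdot\frac{511}{512}\,\|ab\|=(1+\eps)\|ab\|.\qedhere
\]
\end{proof}

\section{Shallow-Light Trees for Arbitrary Point Sets}\label{sec:slt}

We work in scaled coordinates, and fix the constant $\gamma=2^{-11}$. The next lemma connects a set of points to a source above it, allowing each point one initial jump.

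\begin{lemma}\label{lem:slt}
Let $s$ be a point, let $r>0$, and let $A$ be a finite set such that $\|ps\|_*\leq r$ and $y(s)-y(p)\geq\gamma r$ for all $p\in A$. Then there is a geometric graph $T$ of weight $O(r)$ such that for every $p\in A$ there are a point $p'\in A$ and a $p's$-path $P$ in $T$ with $\exc(pp')+\exc(P)=O(\eps r)$.
\end{lemma}
\begin{proof}
We may assume that $A\neq\emptyset$ and, after a translation and a uniform scaling, that $s$ is the origin and $r=1$.

\smallskip\noindent\emph{Thinning.}
Starting with $B=\emptyset$, scan $A$ by nonincreasing $y$-coordinate, and add $p$ to $B$ unless $B$ already contains a point $p'$ with $\exc(pp')\leq\eps$. At the end, every $p\in A$ has a point $p'\in B$, possibly $p$ itself, with $\exc(pp')\leq\eps$. It remains to connect $B$ to $s$.

If $p$ entered $B$ after $q$, then the segment $pq$ has $\Delta y\geq0$ and $\eps\,\Delta x^2+\Delta y^2>(\Delta y+\eps)^2$. Expanding the square, we see that any two distinct points of $B$ satisfy
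\begin{equation}\label{eq:flat}
\Delta x^2>2\,|\Delta y|+\eps.
\end{equation}

\smallskip\noindent\emph{Construction.}
Let $m$ be the least integer with $2^{1-m}\leq\sqrt\eps$. Repeated bisection partitions $[-1,1]$ into $2^j$ intervals of length $2^{1-j}$ at each level $j=0,\ldots,m$. Classifying the points of $B$ by the interval that contains their $x$-coordinate splits $B$ into $n_j\leq2^j$ nonempty \emph{groups} of level $j$. We regard groups of different levels as distinct. By~\eqref{eq:flat}, the $y$-coordinates within a group of level $j$ differ by at most $2\cdot4^{-j}$, and every group of level $m$ is a single point.

For a group $K$ of level $j$, let $t_K$ be a highest point of $K$, and place a Steiner point $v_K$ vertically above $t_K$ at distance $\frac\gamma2\,3^{-j}$. The graph $T$ has three kinds of edges.
\begin{itemize}
\item For each group $K$ of level $m$, it has the vertical edge $t_Kv_K$. This edge has weight $O(3^{-m})$ and excess $0$.
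\item For groups $K'\subseteq K$ of levels $j+1$ and $j$, it has the edge $v_{K'}v_K$. Here $\Delta x\leq2^{1-j}$ and
\[
\gamma\,3^{-j-1}\leq\Delta y\leq\gamma\,3^{-j-1}+2\cdot4^{-j}.
\]
By~\eqref{eq:excess}, the excess is $O(\eps\,(3/4)^j)$. Since $j<m$, we have $\eps<4^{1-j}$, so the excess is also $O(3^{-j})$. The weight, which is $\Delta y$ plus the excess, is therefore $O(3^{-j})$.
\item For the group $K$ of level $0$, it has the edge $v_Ks$. Here $\Delta x\leq1$ and $\gamma/2\leq\Delta y\leq1$, so the weight is $O(1)$ and the excess is $O(\eps)$.
\end{itemize}

\smallskip\noindent\emph{Lightness analysis.}
Adding up the weights level by level gives
\begin{equation}\label{eq:treeweight}
\|T\|=O\Bigl(r\sum_{j=0}^m n_j\,3^{-j}\Bigr),
\end{equation}
which is $O(r)$ because $n_j\leq2^j$.

\smallskip\noindent\emph{Source-stretch analysis.}
From $p'\in B$, go through the points $v_K$ of the groups that contain $p'$, from level $m$ to level $0$, and then to $s$. This path has excess $O\bigl(\eps+\sum_{j\geq0}\eps\,(3/4)^j\bigr)=O(\eps)$.
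\end{proof}

Reflection in a horizontal line, followed by reversal of all paths, preserves weight and rise. So the lemma has a mirror image for sets $A$ above $s$. It provides, for each $q\in A$, a path from $s$ to some $q'\in A$ which, followed by $q'q$, has excess $O(\eps r)$.

\section{Construction of Routes in One Direction}\label{sec:dir}

We now place the trees of Lemma~\ref{lem:slt} along the edges of a $5$-spanner.

\dirlemma*

\begin{proof}
Use the scaled coordinates for $u$ and $\eps$. Lemma~\ref{lem:five}, applied to the points $(x(p),y(p))$ for $p\in S$, gives a graph $H$ on $S$ that is a $5$-spanner with respect to scaled length. It satisfies
\[
\|H\|_*\leq15\,\|\MST(S)\|_*\leq15\,\eps^{-1/2}\|\MST(S)\|.
\]

\smallskip\noindent\emph{Construction.}
For each edge $e$ of $H$, put $r_e=32\,\|e\|_*$. Divide $e$ into $32$ equal parts, and call their $33$ endpoints the \emph{hubs} of $e$. For each hub $s$ of $e$, apply Lemma~\ref{lem:slt} and its mirror image, respectively, with source $s$ and $r=r_e$ to the sets
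\begin{align*}
A^-(e,s)&=\{p\in S:\ \|ps\|_*\leq r_e,\ \ y(s)-y(p)\geq\gamma r_e\},\\
A^+(e,s)&=\{q\in S:\ \|sq\|_*\leq r_e,\ \ y(q)-y(s)\geq\gamma r_e\}.
\end{align*}
Let $G_u$ be the union of all these trees.

\smallskip\noindent\emph{Lightness analysis.}
Each edge $e$ contributes $66$ trees of weight $O(\|e\|_*)$. Hence $\|G_u\|=O(\|H\|_*)=O(\eps^{-1/2}\|\MST(S)\|)$.

\smallskip\noindent\emph{Stretch analysis.}
Let $a,b\in S$ be as in the statement, and put $h=y(b)-y(a)>0$. Since $\tan(\frac12\sqrt\eps)\leq\sqrt\eps$, the segment $ab$ has $\Delta x\leq h$. Thus $h\leq\|ab\|\leq\|ab\|_*\leq\sqrt2\,h$, and $H$ contains an $ab$-path $P$ with $\|P\|_*\leq5\sqrt2\,h\leq8h$.

Call a subpath $P'$ of $P$ with at least one edge \emph{steep} if $\|P'\|_*\leq64\,\rise(P')$. The path $P$ itself is steep. Cut $P$ at vertices into \emph{as many steep subpaths as possible}, say $P_1,\ldots,P_k$. Their rises $h_1,\ldots,h_k$ are positive and sum to $h$. Call $P_i$ \emph{good} if $\|P_i\|_*\leq16h_i$, and \emph{bad} otherwise. The bad subpaths have total rise at most $\|P\|_*/16\leq h/2$, so the good ones have total rise at least $h/2$. We replace each $P_i$ by a route from its first vertex $p$ to its last vertex $q$.

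\smallskip\noindent\textbf{Case~1: $P_i$ is bad.}
Use the single jump $pq$. Steepness gives $\Delta x\leq64h_i$, so $\exc(pq)=O(\eps h_i)$ by~\eqref{eq:excess}.

\smallskip\noindent\textbf{Case~2: $P_i$ is good.}
Consider the closed horizontal strip
\[
W=\{z:\ y(p)+h_i/4\leq y(z)\leq y(q)-h_i/4\}.
\]
No vertex of $P_i$ lies in $W$. Indeed, such a vertex would split $P_i$ into two subpaths of rise at least $h_i/4$ and scaled length at most $16h_i$. Both would be steep, contrary to the maximality of $k$.

Therefore a single edge $e$ of $P_i$ runs from below $W$ to above $W$. It satisfies $h_i/2\leq\|e\|_*\leq16h_i$, that is,
\[
16h_i\leq r_e\leq512h_i.
\]
The $y$-coordinates of consecutive hubs of $e$ differ by at most $\|e\|_*/32\leq h_i/2$, which is the height of $W$. So some hub $s$ of $e$ lies in $W$. Since $s$ lies on $P_i$, we have $\|ps\|_*\leq16h_i\leq r_e$. Since $s\in W$, we have $y(s)-y(p)\geq h_i/4\geq\gamma r_e$. Thus $p\in A^-(e,s)$, and symmetrically $q\in A^+(e,s)$.

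The two trees at $s$ now give a route: jump from $p$ to some $p'\in A^-(e,s)$, follow the first tree to $s$ and the second to some $q'\in A^+(e,s)$, and jump to $q$. By Lemma~\ref{lem:slt}, its excess is $O(\eps r_e)=O(\eps h_i)$. The part from $p'$ to $q'$ lies in $G_u$ and weighs at least $y(q')-y(p')\geq2\gamma r_e\geq h_i/64$.

\smallskip
The concatenation of the $k$ routes is an $ab$-route of rise $h$ and excess $O(\eps h)$. Its weight is therefore at most $(1+c\eps)\|ab\|$ for an absolute constant $c$. The good subpaths contribute edges of $G_u$ of total weight at least $h/128\geq\|ab\|/256$.
\end{proof}

The proof of Theorem~\ref{thm:plane} is now complete.

\section{Upper Bound in Higher Dimensions}\label{sec:high}

In this section, constants may depend on $d$. For $d\geq3$, a single tree can weigh much more than $r$, because the bound $n_j\leq2^j$ fails. We show that it still holds on average, up to a factor of $O(j+1)$, which the geometric series absorbs.

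In place of Lemma~\ref{lem:five} we use the \emph{greedy $2$-spanner}. It examines all pairs of points by nondecreasing distance, and inserts $pq$ unless it already has a $pq$-path of weight at most $2\|pq\|$. For every finite $S\subset\R^d$, its weight is $O(\|\MST(S)\|)$~\cite{DNS95,NS07}.

A \emph{dyadic cube} is a set $Q=2^i(z+[0,1)^d)$ with $i\in\mathbb{Z}$ and $z\in\mathbb{Z}^d$. Its side length is $\ell(Q)=2^i$. Given a geometric tree $M$, viewed as a subset of $\R^d$, let $\varphi(Q)$ be the sum of the measures of the projections of $M\cap Q$ to the $d$ coordinate axes. Let $\varphi_j(Q)$ be the sum of $\varphi$ over the dyadic subcubes of $Q$ with side length $2^{-j}\ell(Q)$.

\begin{lemma}\label{lem:telescope}
If $M$ has length $L$, then for every finite set $\mathcal Q$ of dyadic cubes and every integer $j\geq0$,
\[
\sum_{Q\in\mathcal Q}\varphi_j(Q)\leq d\sum_{Q\in\mathcal Q}\ell(Q)+jdL.
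\]
\end{lemma}
\begin{proof}
Every dyadic cube satisfies $\varphi(Q)\leq d\,\ell(Q)$ and, by subadditivity, $\varphi(Q)\leq\varphi_j(Q)$. Let $\Phi_i$ be the sum of $\varphi$ over all dyadic cubes of side length $2^i$. Projections do not increase length, so $0\leq\Phi_i\leq dL$. If the side lengths in $\mathcal Q$ range from $2^\alpha$ to $2^\beta$, then
\[
\sum_{Q\in\mathcal Q}\bigl(\varphi_j(Q)-\varphi(Q)\bigr)\leq\sum_{i=\alpha}^{\beta}(\Phi_{i-j}-\Phi_i)\leq jdL,
\]
since at most $j$ positive terms survive the cancellation.
\end{proof}

\spacetheorem*

\begin{proof}
Now $x(p)\in\R^{d-1}$ is the component of $p$ orthogonal to $u$, multiplied by $\eps^{-1/2}$, and $\Delta x$ is a Euclidean distance in $\R^{d-1}$. We make three changes to the construction.
\begin{itemize}
\item In Section~\ref{sec:redux}, we need $O(\eps^{-(d-1)/2})$ unit vectors.
\item In Section~\ref{sec:slt}, the groups of level $j$ come from the nested partitions of $[-1,1]^{d-1}$ into cubes of side length $2^{1-j}$, and $m$ is the least integer with $\sqrt d\,2^{1-m}\leq\sqrt\eps$. The estimates for the individual edges, and hence~\eqref{eq:treeweight} and the excess bound, change only by constant factors.
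\item In Section~\ref{sec:dir}, we let $H$ be the greedy $2$-spanner with respect to scaled length.
\end{itemize}
The stretch analysis is unchanged. From now on, all distances and dyadic cubes refer to the scaled coordinates of a fixed direction $u$. Let $M$ be a minimum spanning tree of $S$ in these coordinates, and let $L=\|M\|_*\leq\eps^{-1/2}\|\MST(S)\|$. We have $\|H\|_*=O(L)$, and it suffices to prove that $\|G_u\|=O(L)$.

\smallskip\noindent\emph{Weight of one tree.}
For an edge $e$ of $H$, let $\ell_e$ be the power of $2$ with $4d\,\ell_e\leq\|e\|_*<8d\,\ell_e$. Let $\mathcal Q_e$ consist of the $O(1)$ dyadic cubes of side length $\ell_e$ within distance $2r_e$ of $e$.

Consider a tree $T$ at a hub of $e$ and a level $j$, and put $w=2^{-j}\ell_e$. The $n_j$ points $t_K\in S$ of this level have $x$-coordinates in distinct cells of a grid of side length $2^{1-j}r_e>w$. So they occupy $\Omega(n_j)$ dyadic cubes of side length $w$. An occupied cube and its neighbors form a block of $3^d$ cubes, whose diameter is less than $\|e\|_*$. The tree $M$ meets the central cube and contains both endpoints of $e$, so it leaves the block. On its way out it advances by at least $w$ along some axis. Hence $\varphi$ sums to at least $w$ over the block. Each cube of a block lies in a member of $\mathcal Q_e$ and belongs to at most $3^d$ blocks. Thus $n_jw=O(\sum_{Q\in\mathcal Q_e}\varphi_j(Q))$. As $r_e=O(2^jw)$, the bound~\eqref{eq:treeweight} becomes
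\begin{equation}\label{eq:local}
\|T\|=O\Bigl(\sum_{j\geq0}(2/3)^j\sum_{Q\in\mathcal Q_e}\varphi_j(Q)\Bigr).
\end{equation}

\smallskip\noindent\emph{Bounded overlap.}
We claim that a dyadic cube $Q$ belongs to $\mathcal Q_e$ for only $O(1)$ edges $e$. With $\rho=4d\,\ell(Q)$, all such edges have scaled length in $[\rho,2\rho)$ and lie within distance $O(\rho)$ of $Q$. Cover this region by $O(1)$ sets of diameter $\rho/4$. Suppose that two of the edges, $pq$ and $p'q'$, join the same pair of sets, so that $\|pp'\|_*,\|qq'\|_*\leq\rho/4$, and that $pq$ was inserted first. When $p'q'$ was examined, $H$ already had a $p'q'$-path of scaled length at most
\[
2\|p'p\|_*+\|pq\|_*+2\|qq'\|_*\leq\|pq\|_*+\rho\leq2\|p'q'\|_*.
\]
So $p'q'$ would not have been inserted. This proves the claim.

\smallskip\noindent\emph{Lightness analysis.}
Let $\mathcal Q=\bigcup_e\mathcal Q_e$, so that $\sum_{Q\in\mathcal Q}\ell(Q)=O(\|H\|_*)=O(L)$. Sum~\eqref{eq:local} over the $66$ trees of every edge. The claim and Lemma~\ref{lem:telescope} give
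\[
\|G_u\|=O\Bigl(\sum_{j\geq0}(2/3)^j\sum_{Q\in\mathcal Q}\varphi_j(Q)\Bigr)
=O\Bigl(\sum_{j\geq0}(2/3)^j(j+1)L\Bigr)=O(L).\qedhere
\]
\end{proof}

\section{Conclusion and Outlook}\label{sec:conclusion}

Together with the lower bound of Bhore and T\'oth~\cite[Theorem~1]{BT22}, which we have not reproved, our theorems show that the worst-case lightness of Steiner $(1+\eps)$-spanners is $\Theta(\eps^{-d/2})$ for every fixed $d\geq2$. We made no attempt to optimize the constants.

The planar construction also bounds the number of Steiner points, which is left uncontrolled in~\cite{BT22}. For $n$ input points, each of the $O(\eps^{-1/2})$ planar graphs $H$ has $O(n)$ edges, and each tree has $O(2^m)=O(\eps^{-1/2})$ edges. The spanner in Theorem~\ref{thm:plane} therefore has $O(n/\eps)$ edges and Steiner points. If weight is ignored, the optimal number of edges is about $n/\sqrt\eps$~\cite{BT22,LS19}. Bhore and T\'oth conjecture that the optimal weight and the optimal number of edges cannot be attained together, and our results leave this question open.

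\end{document}
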